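\documentclass{amsart}
\usepackage{amssymb}
\usepackage{a4wide}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}
\newtheorem{problem}[lemma]{Problem}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\renewcommand{\theenumi}{\alph{enumi}}

\newcommand{\gal}{\operatorname{Gal}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Qbar}{\bar{\mathbb{Q}}}
\newcommand{\fo}{\mathfrak{o}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fP}{\mathfrak{P}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fr}{\mathfrak{r}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
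\newcommand{\cH}{\mathcal{H}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\step}[2]{\medskip\noindent\textsc{Step #1:} \textit{#2.}}

\begin{document}

\title{Maximal non-PAC fields of algebraic numbers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct an algebraic extension of $\Q$ that is not pseudo
algebraically closed (PAC), although all of its proper algebraic
extensions are. This field is Hilbertian, has a free absolute Galois
group, has no ordering, and all of its Henselizations are algebraically
closed. In particular we solve a problem of Fried and Jarden.

The main tool is a construction of number fields over which a given
variety acquires a point, while a fixed curve of genus at least two
acquires none.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{Recognizing PAC fields}
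A field is \emph{pseudo algebraically closed} (PAC) if every
geometrically integral variety over it has a rational point. Two
necessary conditions are classical. By a theorem of Ax, the absolute
Galois group of a PAC field is projective \cite[Theorem~11.6.2]{FJ}. By
the work of Frey and Prestel \cite[Section~11.5]{FJ}, a PAC field is
\emph{locally closed}. By this we mean that it is not formally real and
that its Henselization at each nontrivial valuation is separably closed.

Above a field that is already PAC, projectivity is decisive.
Bary-Soroker \cite{BS} shows that an algebraic extension of such a field
is a PAC extension exactly when the two absolute Galois groups form a
projective pair. He asks what group theory can say over other base
fields, and recalls that $\Q^{\rm ab}$ has a projective absolute Galois
group without being PAC. But $\Q^{\rm ab}$ fails for a local reason. A
field $M\subseteq\Qbar$ is locally closed if and only if $\gal(M)$ meets
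every decomposition group of $\gal(\Q)$ trivially, and this condition
implies projectivity. It is therefore the natural candidate for a group
theoretic description of the PAC subfields of $\Qbar$.

Geyer and Jarden \cite{GJ} constructed locally closed fields that are
not PAC. Their fields, like the curve-excluding fields of Johnson and Ye
\cite{JY}, are obtained by adjoining generic points of varieties
infinitely many times. Fried and Jarden ask for an infinite example of
finite transcendence degree over the prime field
\cite[Problem~11.5.9(b)]{FJ}. We give one that is algebraic over $\Q$,
and is even maximal among the non-PAC subfields of $\Qbar$.

\begin{theorem}\label{thm:main}
Every number field is contained in a field $M\subseteq\Qbar$ with the
following properties.
\begin{enumerate}
\item There is a smooth projective curve $C$ over $M$, of genus at least
$2$, such that a smooth geometrically integral $M$-variety has an
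$M$-point if and only if it has no rational map to $C$ over $M$. In
particular $C(M)=\emptyset$, and $M$ is not PAC.
\item Every proper algebraic extension of $M$ is PAC.
\item $M$ is locally closed.
\item $M$ is Hilbertian and ample, and $\gal(M)$ is free of countably
infinite rank.
\end{enumerate}
\end{theorem}

The proper open subgroups of $\gal(M)$ are isomorphic to $\gal(M)$, and
they too avoid all decomposition groups. Yet their fixed fields are PAC.
So the criterion of \cite{BS} fails, already for the trivial extension,
if the base field is only assumed to satisfy (c) and (d).

By (a) and (b), $M$ is a model of the theory $C\mathrm{XF}$ of Johnson
and Ye. The passage from (a) to the other properties follows their work
(see also Srinivasan \cite{Sri}). What is new is that (a) can hold for a
field of algebraic numbers.

\subsection{Adding points to one variety and not to another}
If $V$ has no rational map to $C$, then $C$ has no point over the
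function field of $V$. To stay inside $\Qbar$ we must replace the
generic point of $V$ by a closed point.

\begin{theorem}\label{thm:special}
Over every number field $K$ containing $\sqrt{-1}$ there is a smooth
projective curve $C$ of genus at least $2$ with the following property.
If a geometrically integral $K$-variety $V$ has no rational map to $C$
over $K$, then the closed points $P\in V$ with $C(K(P))=\emptyset$ are
Zariski dense.
\end{theorem}

This is in the spirit of the question of Graber, Harris, Mazur and Starr
on arithmetically surjective morphisms \cite{GHMS}. The closest earlier
result we know is the diophantine stability theorem of Mazur and Rubin
\cite{MR}, which provides \emph{cyclic} extensions in which a curve
gains no points. An arbitrary variety is not known to have points even
over solvable extensions, so we need a different method.

If one asks only for a locally closed field that is not PAC, a curve of
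genus one suffices. The argument is then much shorter, and it works
inside the maximal solvable extension $\Q^{\rm solv}$ of $\Q$.

\begin{theorem}\label{thm:solv}
The field $\Q^{\rm solv}$ has a locally closed subfield that is not PAC.
\end{theorem}

We do not decide whether $\Q^{\rm solv}$ itself is PAC. Note also that
torsors under abelian varieties cannot account for
Theorem~\ref{thm:main}. By (b) and (d), every geometrically integral
$M$-variety has points over extensions of degrees $2$ and $3$, so all
such torsors over $M$ are trivial.

\subsection{The method}
We take $C$ inside a power of an elliptic curve with complex
multiplication, and exclude its rational points by a $p$-adic descent
obstruction, of the kind studied in \cite{Sto}. We cannot bound the
relevant Selmer groups over $K(P)$. Instead we construct $P$ together
with many $S$-units of $K(P)$ (Section~\ref{sec:units}). By reciprocity,
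these units force the local components of each Selmer class to behave
like an additive function on the divisor classes of $V$. In the limit
such a function comes from a homomorphism of abelian varieties with
$p$-adic coefficients (Section~\ref{sec:systems}). If the obstruction
were lost over every $K(P)$, this would either produce a map $V\to C$,
or show that there was no obstruction over $K$
(Section~\ref{sec:obstructed}).

Several ideas are borrowed. Prescribing a function along a divisor comes
from Moret-Bailly \cite{MB}, and the combination of Dirichlet's theorem
with reciprocity from Salberger \cite{Sal}. Our compatible systems are
modeled on the data of Wiesend \cite{Wie}. Recovering a morphism from
$p$-adic differentials is familiar from Mochizuki \cite{Moc}.

From now on a \emph{curve} is smooth, projective and geometrically
integral, and a \emph{prime} is non-archimedean.

\section{Closed points with prescribed units}\label{sec:units}

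\subsection{The statement}
In this section $K$ is a totally imaginary number field, $m>1$ is odd,
and $K'/K$ is a finite Galois extension with group $G$ such that
$\mu_m\subseteq K'$. Let $V$ be a curve over $K$. Let $F\in K(V)$ be a
nonconstant function whose zeros are simple and whose poles have orders
divisible by $m$. Let $Y$ be its scheme of zeros, $K(Y)$ the
corresponding \'etale algebra, and $A=K(Y)\otimes_KK'$.

Let $S$ be a finite set of primes of $K$ containing the divisors of $m$.
For an \'etale $K$-algebra $Z$ put $Z_S=\prod_{v\in S}Z\otimes_KK_v$.
Let $Z(S)$ be the finite subgroup of $Z^\times/Z^{\times m}$ of classes
whose valuations at all primes not over $S$ are divisible by $m$. The
product of the Hilbert symbols is a $G$-equivariant pairing
\[
\langle\ ,\ \rangle\colon I\times I\to\mu_m,\qquad
I=A_S^\times/A_S^{\times m}.
\]

Let $u$ be a prime of $K'$ over $S$, and let $f\in K'_u(V)^\times$ have
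its divisor supported on $Y$. Its leading coefficients
\[
\partial f(y)=(fF^{-\ord_yf})(y),\qquad y\in Y_{K'_u},
\]
form an element $\partial f$ of the factor $(K(Y)\otimes_KK'_u)^\times$
of $A_S^\times$. Let $R\leq I$ be generated by the classes of all these
elements, for all $u$. It is a $G$-stable subgroup.

\begin{theorem}\label{thm:units}
Let $U\leq A(S)$ be a $G$-stable subgroup, let $R_0\leq R$ be orthogonal
to the image of $U$ in $I$, and let $K^\sharp/K$ be a finite extension.
Then there are a closed point $P\in V$, with $L=K(P)$ linearly disjoint
from $K^\sharp$ over $K$, and a decomposition of $K_S$-algebras
\[
L_S\cong K(Y)_S\times Z
\]
with the following property. If $\xi\in I$ lies in $R_0$ or in the image
of $U$, then $(\xi,1)$ is the localization of an element of
$(L\otimes_KK')(S)$.
\end{theorem}

\subsection{Monic functions}
In proving Theorem~\ref{thm:units} we may enlarge $S$, extending the
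elements of $R_0$ by $1$ at the new primes. Indeed, orthogonality is
preserved, and the prescribed components at the new primes have
valuations divisible by $m$.

Let $\fo$ and $\fo'$ be the rings of $S$-integers of $K$ and $K'$. We
take $S$ so large that $\fo'/\fo$ is \'etale, that every element of $U$
is represented by an $S$-unit, and that $F$ extends to a finite flat map
$\cV\to\mathbb P^1_\fo$ on a smooth projective model of $V$, \'etale
over $0$ and with polar divisor divisible by $m$. Put
\[
\tau=\frac1{1-F},\qquad t=F\tau=\tau-1.
\]
Then $t$ cuts out the closure of $Y$, and the divisor of zeros of $\tau$
on $\cV$ is divisible by $m$. Let $\cX$ be the polar divisor of $\tau$.
Its generic fiber $X$ is the divisor $F=1$. Write
\[
\cB_n=H^0(\cV,\mathcal O(n\cX)),\qquad \cB=\bigcup_n\cB_n,\qquad
\cB'=\cB\otimes_\fo\fo'.
\]

A function in $\tau^n+\cB_{n-1}$, possibly after an extension of
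scalars, is called \textbf{monic of degree $n$}. For such a function $g$
the quotient $g/\tau^n$ equals $1$ along $\cX$. Hence the scheme of
zeros of $g$ is finite and flat over the ring of scalars.

\begin{lemma}\label{lem:hilbert}
Let $\Lambda\subseteq\cB$ be a finitely generated $\fo$-module of rank
at least $2$, and let $s_1\in\cB$. Assume that the functions in
$s_1+\Lambda$ have no common zero on $V\smallsetminus X$. Prescribe
nonempty open subsets of $s_1+\Lambda\otimes K_v$ for $v\in S$, and of
$s_1+\Lambda\otimes\fo_v$ for finitely many $v\notin S$. Then some
$s\in s_1+\Lambda$ lies in all these sets and cuts out on
$V\smallsetminus X$ a single reduced closed point, whose residue field
is linearly disjoint from $K^\sharp$.
\end{lemma}

\begin{proof}
The pairs $(x,s)$ with $x\in V\smallsetminus X$, $s\in s_1+K\Lambda$ and
$s(x)=0$ form an affine bundle over a dense open subset of $V$. This
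geometrically integral variety is dominant and generically finite over
the affine space $s_1+K\Lambda$. So the last requirement holds on a
Hilbert subset. By strong approximation, the functions satisfying the
local conditions contain a coset of a full $\mathcal O_K$-lattice. Such
a coset meets every Hilbert subset, by Hilbert's irreducibility theorem
for integral points \cite[Section~13.3]{FJ}.
\end{proof}

Let $u$ be a prime of $K'$ over $S$. Fix $0<\rho<1$ such that the
binomial series of $(1+x)^{1/m}$ converges for $|x|_u<\rho$. Call a
point $z\in V(\overline{K'_u})$ \textbf{split} if $F(z)=\alpha^m(1+x)$
with $\alpha\in K_u'^\times$ and $|x|_u<\rho$. Then $F(z)$ is a nonzero
$m$th power in $K'_u(z)$. The split points form an open set containing
$X$.

\begin{lemma}\label{lem:local}
Let $f\in K'_u(V)^\times$ have its divisor supported on $Y$. For every
large $n$ there is a nonempty open set of monic functions $g$ of degree
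$n$ over $K'_u$ such that all zeros of $g$ are split and
$g|_Y=\partial f$ modulo $m$th powers.
\end{lemma}

\begin{proof}
The zeros of a nonzero section of $\mathcal O(nX)$ vary continuously
with the section. So both conditions are open, and it suffices to find
one $g$.

Choose $d$ such that $e_y=\ord_yf+d>0$ for all $y\in Y_{K'_u}$, and put
$a=ft^d$. In the local parameter $F$ at $y$ we have
$a=\partial f(y)F^{e_y}+\cdots$. For a fixed large $n_1$ and small
$\epsilon\in K'_u$, the local expansions define a linear map
\[
\cB_{n_1}\otimes K'_u\longrightarrow
\prod_yK'_u(y)[F]\big/\big(F(F-\epsilon^m)^{e_y}\big).
\]
It depends continuously on $\epsilon$, and for $\epsilon=0$ it is
surjective by Riemann--Roch. Hence there are functions $a_\epsilon$,
tending to $a$ as $\epsilon\to0$, with image
$\big(\partial f(y)(F-\epsilon^m)^{e_y}\big)_y$.

Fix a small $\epsilon\neq0$. The $e_y$ zeros of $a_\epsilon$ near $y$
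all lie at $F=\epsilon^m$, and the remaining zeros are near $X$. So they
are all split. Moreover $a_\epsilon(y)=\partial f(y)(-\epsilon)^{me_y}$.
For $n>n_1$ and small $\beta\neq0$, the section
$\beta^m\tau^n+a_\epsilon$ of $\mathcal O(nX)$ is close to $a_\epsilon$.
Thus $g=\tau^n+\beta^{-m}a_\epsilon$ is as required.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:units}}
We first construct a monic function for each element of $R_0$ and of
$U$. Then we choose $P$ so that the values of these functions at $P$ are
the required classes.

\step{A}{The functions attached to $R_0$}
Fix a large multiple $n$ of $m$. By Lemma~\ref{lem:local}, and
Lemma~\ref{lem:hilbert} over $K'$, for every $r\in R_0$ there is a monic
$g_r\in\cB'$ of degree $n$ such that
\begin{itemize}
\item $g_r|_Y$ is invertible and has class $r$ in $I$,
\item the zeros of $g_r$ are split at every prime over $S$,
\item $g_r$ cuts out a single reduced closed point of $V_{K'}$.
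\end{itemize}
We also arrange that the functions $\sigma g_r$, for
$(\sigma,r)\in G\times R_0$, are pairwise distinct. To do so, prescribe
pairwise distinct approximations at the primes over an auxiliary prime
$v\notin S$ that splits completely in $K'$.

Distinct monic functions of the same degree have distinct divisors. So
the $\sigma g_r$ cut out distinct closed points $W_j$ of $V_{K'}$, which
$G$ permutes freely. Let $\Phi_j$ be the residue field of $W_j$. It is
also the residue field of the image of $W_j$ in $V$. By construction,
\begin{equation}\label{eq:split}
F \text{ is a nonzero $m$th power in every completion of $\Phi_j$ over } S.
\end{equation}
Put $w=\prod_{\sigma,r}\sigma g_r\in\cB$. Then $\cB'/(w)$ is an
$\fo'$-order in $\prod_j\Phi_j$. Choose a finite set $S_1$ of primes of
$\fo$ outside which this order is maximal and $t,\tau$ are units in it.

\step{B}{The functions attached to $U$}
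Represent $\gamma\in U$ by a unit of $\cB'/(t)$, also denoted $\gamma$.
By the Chinese remainder theorem it lifts to some $a_0\in\cB'$ that
vanishes at none of the finitely many closed points of $\Spec\cB'/(w)$
over $S_1$. By Dirichlet's theorem for ray classes, there are
$S$-integers $b_j\in\Phi_j$, arbitrarily close to $a_0$ at the primes
over $S_1$, such that $b_j$ generates a prime ideal $\fq_j$ of the ring
of $S$-integers. We take $\fq_j$ of degree one over $K$; it does not lie
over $S_1$.

Put $b=(b_j)_j$. If the approximation is close enough, then $(b-a_0)/t$
lies in $\cB'/(w)$. So there is $a\in\cB'$ with $a\equiv\gamma\pmod t$
and $a\equiv b\pmod w$. For a suitable large $l$, the function
\[
g_\gamma=a+tw\tau^l
\]
satisfies the same congruences and is monic of degree divisible by $m$.

We claim that \emph{$F$ is a nonzero $m$th power modulo $\fq_j$}. Write
$\chi_\fr$ for the $m$th power residue symbol at a prime $\fr$.
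Normalize the Hilbert symbols so that
$(x,x')_\fr=\chi_\fr(x')^{\ord_\fr x}$ when $x'$ is a unit and
$\fr\nmid m$. We apply the product formula to $(F,b_j)$ in $\Phi_j$. The
primes over $S$ contribute nothing, by \eqref{eq:split}. Outside
$S\cup S_1$ only $\fq_j$ contributes. Over $S_1$ we have
$\ord_\fr F\equiv\ord_\fr t\pmod m$, because the divisor of zeros of
$\tau$ is divisible by $m$. Therefore
\[
\chi_{\fq_j}(F)=\prod_{\fr\text{ over }S_1}\chi_\fr(a_0)^{\ord_\fr t}.
\]
Let $g=\sigma g_r$ be the function that cuts out $W_j$. Group the primes
$\fr$ according to their centers $z\in\Spec\cB'/(g)$. We have
$\chi_\fr(a_0)=\chi_z(a_0)^{f_\fr}$, where $f_\fr$ is the residue degree
over $z$, and
\[
\sum_{\fr\mapsto z}f_\fr\ord_\fr t=\operatorname{length}\cB'_z/(t,g).
\]
This length is zero unless $z$ is a prime of $\cB'/(t)$, and then it
equals $\ord_z(g|_Y)$. The product formula in $A$ now gives
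\[
\chi_{\fq_j}(F)=\prod_{z\text{ not over }S}(g|_Y,\gamma)_z
=\langle\sigma r,\gamma\rangle^{-1}.
\]
The right hand side is $1$, since $r$ is orthogonal to
$\sigma^{-1}\gamma\in U$. This proves the claim.

\step{C}{A function on the zeros}
Let $W^{(1)}\subseteq V$ be the image of the zeros of all $g_r$, and
$W^{(2)}\subseteq V$ the image of the zeros of all $g_\gamma$. These
finite sets are disjoint, because all $b_j$ are nonzero. Let $W$ be
their reduced union and $\cW=\Spec\cB/\fa$ its closure, which is finite
and flat over $\fo$. Define $e\in K(W)^\times$ by
\[
e=\tau\ \text{ on }W^{(1)},\qquad e=t\ \text{ on }W^{(2)}.
\]
We claim that
\begin{equation}\label{eq:e}
e\in\begin{cases}
t\cdot(K(W)\otimes K_v)^{\times m}&\text{if }v\in S,\\
(\cB/\fa\otimes\fo_v)^\times\cdot(K(W)\otimes K_v)^{\times m}&\text{if }v\notin S.
\end{cases}
\end{equation}
The first case is \eqref{eq:split}. The second can be checked in the
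complete local ring of each closed point $z\in\cW$. If $z$ lies only on
the closure of $W^{(1)}$, we use that $\tau$ is locally on $\cV$ a unit
times an $m$th power. If $z$ lies on the closure of $W^{(2)}$, then $t$
is a unit at $z$, since every $g_\gamma$ is a unit modulo $t$. If $z$
lies on both closures, then it lies below one of the primes $\fq_j$ of
Step~B, and has the same residue field. By Step~B and Hensel's lemma,
$t/\tau=F$ is then the $m$th power of a unit, so $e$ equals $t$ up to an
$m$th power. This proves \eqref{eq:e}.

\step{D}{The point $P$}
Choose a new integer $n$ so large that $\cB_n\to\cB/\fa^2$ is
surjective, and that $\Lambda=\cB_n\cap\fa$ has rank at least $2$ and no
common zero outside $W\cup X$. As a section of $\mathcal O(nX)$, the
function $t$ has divisor $Y+(n-1)X$. So for $v\in S$ it has an open
neighborhood $\Omega_v$ in $\cB_n\otimes K_v$ on which the following
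hold, for each of the functions $g=g_r,g_\gamma$.
\begin{itemize}
\item Near each point $y$ of $Y_{K_v}$, a function $s\in\Omega_v$ has
exactly one zero. This zero has the same residue field as $y$, and the
value of $g$ there is $g(y)$ times an $m$th power.
\item The other zeros of $s$ in $V\smallsetminus X$ are so close to $X$
that $g/\tau^{\deg g}$, and hence $g$, is an $m$th power at them.
\end{itemize}
The image of $\Omega_v$ in $K(W)\otimes K_v$ is a neighborhood of $t$.

Let $S_2$ be the finite set of primes of $\fo$ over which $\cW$ is not
\'etale. By \eqref{eq:e} and strong approximation there is
$h\in K(W)^\times$, integral outside $S\cup S_2$, such that $e_1=eh^m$
lies in the image of $\Omega_v$ for $v\in S$, and in
$(\cB/\fa\otimes\fo_v)^\times$ for $v\in S_2$. Then $e_1\in\cB/\fa$. It
vanishes at finitely many closed points $z$ of $\cW$. At each of them
$\cW$ is \'etale over $\fo$, and $m\mid\ord_ze_1$.

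We look for a lift $s\in\cB_n$ of $e_1$ that lies in $\Omega_v$ for all
$v\in S$, and that has a simple zero on the fiber of $\cV$ at each of
these points $z$. The latter conditions are open, and they can be met
since $\cB_n\to\cB/\fa^2$ is surjective. The lifts of $e_1$ form a coset
of $\Lambda$. By Lemma~\ref{lem:hilbert} there is such an $s$ that cuts
out a single closed point $P\notin W$ on $V\smallsetminus X$, with
$L=K(P)$ linearly disjoint from $K^\sharp$.

\step{E}{Conclusion}
The choice of the $\Omega_v$ gives the decomposition of $L_S$. It also
shows that $g_r(P)$ and $g_\gamma(P)$ localize to $(r,1)$ and
$(\gamma,1)$. Let $g$ be one of these functions and let $\fr$ be a prime
of $L\otimes K'$ not over $S$. It remains to show that
$m\mid\ord_\fr g(P)$.

Let $z\in\cV_{\fo'}$ be the center of $\fr$. If $z$ lies on $\cX$, then
near $z$ the function $g$ is a unit times $\tau^{\deg g}$, and
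$m\mid\deg g$. If $z$ lies on neither $\cX$ nor $\cW$, then $g$ is a
unit at $z$. Suppose that $z$ lies on $\cW$. Then $e_1(z)=s(z)=0$, so
$\cW$ is \'etale at $z$, and $g$ is a unit times a power of a local
equation $x$ of $\cW$. The scheme $s=0$ is also \'etale at $z$, so its
local ring is the valuation ring of $\fr$. Hence
\[
\ord_\fr x=\operatorname{length}\cB'_z/(x,s)=\ord_ze_1\equiv0\pmod m.
\]
This completes the proof. \qed

\section{Compatible systems of characters}\label{sec:systems}

\subsection{The characters}
Let $k=\Q(i)$ and let $E$ be the elliptic curve $y^2=x^3+x$ over $k$. It
has good reduction outside $2$. We identify $\operatorname{End}E$ with
$\Z[i]$ through the action on $\omega=dx/y$. Fix a prime
$p\equiv1\pmod4$, write $p\Z[i]=\fp\bar\fp$, and embed $k$ into
$k_\fp=\Q_p$. Let $T=\varprojlim E[\fp^n]$. It is a direct summand of
$T_pE$ of rank one, on which $\gal(k)$ acts by a character $\psi$. Let
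$\bar\psi$ be the corresponding character for $\bar\fp$. Then
$\psi\bar\psi$ is the cyclotomic character.

From now until Section~\ref{sec:solv}, number fields are subfields of
$\Qbar$ containing $k$. For a field $L\supseteq k$ and $N\leq\infty$ we
write $L[N]=L(E[p^N])$. This is an abelian extension of $L$.

\begin{definition}
A number field $K$ is \textbf{admissible} if, modulo $p$, the
restriction of $\psi$ to $\gal(K)$ differs both from $1$ and from the
restriction of $\bar\psi$.
\end{definition}

Inertia at $\fp$ acts trivially on $E[\bar\fp]$, so it acts on $E[\fp]$
by the cyclotomic character. Hence $K$ is admissible if $p$ is
unramified in $K$. Admissibility passes to finite extensions that are
linearly disjoint from $K[1]$.

\begin{definition}
A \textbf{$\psi$-character of level $N$} over a number field $L$ is a
continuous homomorphism $c\colon\gal(L[N])\to T/p^NT$, unramified
outside $2p$, such that
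\[
c(\sigma x\sigma^{-1})=\psi(\sigma)c(x)\qquad\text{for all }\sigma\in\gal(L).
\]
For $N=\infty$ the target is $T$, and we denote the group of these
characters by $H(L)$.
\end{definition}

An element $\sigma\in\gal(k)$ carries $c$ to the $\psi$-character
$(\sigma c)(x)=\psi(\sigma)c(\sigma^{-1}x\sigma)$ over $\sigma L$.
Kummer theory, followed by the projection $T_pE\to T$, gives a map
$\kappa\colon E(L)\to H(L)$.

We record three consequences of the inflation-restriction sequence. They
use Sah's lemma: if a central element of a group acts on a module as a
scalar $a$, then $a-1$ kills the cohomology.
\begin{itemize}
\item[(H1)] If $L$ is admissible and $c\in H(L)$, then $c$ modulo $p^N$
is the restriction of a $\psi$-character of level $N$.
\item[(H2)] For any $L$ and $j$, only finitely many equivariant
continuous homomorphisms $\gal(L[\infty])\to T/p^jT$ are unramified
outside $2p$.
\item[(H3)] For any $L$, restriction identifies $H^1(L,T\otimes\Q)$ with
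the group of equivariant continuous homomorphisms
$\gal(L[\infty])\to T\otimes\Q$.
\end{itemize}
Indeed, $\gal(L[\infty]/L)$ has trivial cohomology with the coefficients
in (H1) and (H3), and finite cohomology with those in (H2). Also, only
finitely many classes in $H^1(L,T/p^jT)$ are unramified outside $2p$.

For a prime $\fP$ of $\Qbar$ we write $L_\fP$ for the completion of $L$
at $\fP$. We identify $\gal(L_\fP)$ with the decomposition group of
$\fP$ in $\gal(L)$.

\subsection{Forcing linear equivalence}

\begin{proposition}\label{prop:finite}
Let $K$ be admissible, $K^\sharp/K$ a finite extension, $V$ a curve over
$K$, and $N\geq1$. Let $Y_0\subseteq V(\Qbar)$ be finite and
$\gal(K)$-stable. Let $\cD$ be a finite set of principal divisors on
$V_{\Qbar}$ supported on $Y_0$. Then there is a closed point $P\in V$ of
degree at least $|Y_0|$, with $L=K(P)$ linearly disjoint from
$K^\sharp$, that has the following property.

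For every $\psi$-character $c$ of level $N$ over $L$ there are
$\psi$-characters $c_y$ of level $N$ over $K(y)$, for $y\in Y_0$, such
that:
\begin{enumerate}
\item $c_{\sigma y}=\sigma c_y$ for all $\sigma\in\gal(K)$.
\item If $D=\sum n_yy\in\cD$, then $\sum n_yc_y=0$ on $\gal(K_D[N])$,
where $K_D$ is generated over $K$ by the points of the support of $D$.
\item For every $y\in Y_0$ and $\fP\mid\fp$ there is $\sigma\in\gal(K)$
such that $(\sigma L)_\fP=K(y)_\fP$, and $c_y=\sigma c$ on
$\gal(K(y)_\fP[N])$.
\end{enumerate}
\end{proposition}

\begin{proof}
We use Section~\ref{sec:units} with $m=p^N$ and $K'=K[N]$. We may assume
that $K'\subseteq K^\sharp$.

\step{A}{The choice of $F$ and $S$}
Take a closed point $x$ outside $Y_0$. For large $n$, the linear system
$|mnx-Y_0|$ contains a reduced divisor disjoint from $x$ and $Y_0$. This
gives a function $F_0$ with polar divisor $mnx$ and with a reduced
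scheme of zeros $Y\supseteq Y_0$.

For $D\in\cD$ choose $f_D\in K_D(V)$ with divisor $D$. Let $\Gamma_D$ be
the Galois group of the maximal abelian extension of $K_D[N]$ of
exponent dividing $m$ that is unramified outside $2p$. It is finite. By
Chebotarev's theorem, each element of $\Gamma_D$ is the Frobenius of a
prime $\fr$ of $K_D[N]$ that is unramified and of degree one over $K$.
We choose such a prime so that the prime $v$ of $K$ below it does not
divide $2p$, and so that the finitely many numbers
\[
(f_DF_0^{-\ord_yf_D})(y),\qquad y\in Y(\Qbar),
\]
are units at all primes over $v$.

Choose $\lambda\in K^\times$ of valuation $1$ at each of the finitely
many primes $v$ so obtained, and put $F=\lambda F_0$. Let $S$ contain
these primes and the divisors of $2p$, and be so large that the
$S$-class groups of the factors of $A$ are trivial.

\step{B}{Orthogonality}
As $K$ is admissible, the abelian group $G$ contains an element
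$\delta$, of order dividing $p-1$, with
$\psi(\delta)\not\equiv\bar\psi(\delta)\pmod p$. Every
$(\Z/m)[G]$-module is the direct sum of its eigenspaces for $\delta$. We
mark the eigenspace of $\psi(\delta)$ by a superscript $+$. For
$\xi,\xi'\in I^+$ we have
\[
\langle\xi,\xi'\rangle^{\psi(\delta)\bar\psi(\delta)}
=\langle\delta\xi,\delta\xi'\rangle
=\langle\xi,\xi'\rangle^{\psi(\delta)^2},
\]
so $\langle\xi,\xi'\rangle=1$. Thus Theorem~\ref{thm:units} applies to
$U=A(S)^+$ and $R_0=R^+$. Let $P$ be the point it provides. Its degree
is at least that of $Y$.

\step{C}{The characters $c_y$}
View $c$ as a character of the idele class group of
$L[N]=L\otimes_KK'$. Define
\[
\theta\colon I\to T/mT,\qquad \theta(\xi)=c(\xi,1),
\]
where all components outside $S$ are $1$. The map $\theta$ is
$G$-equivariant, so it kills every eigenspace other than $I^+$. By the
choice of $P$ and Artin reciprocity, it also kills $R^+$ and the image
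of $A(S)^+$. Hence $\theta$ kills $R$ and the image of $A(S)$.

Since the $S$-class groups are trivial, the quotient of $I$ by the image
of $A(S)$ is the idele class group of $A$ modulo $m$th powers and units
outside $S$. So $\theta$ is an idele class character of $A$. Its
components over $S$ are components of $c$, hence it is unramified
outside $2p$. A point $y\in Y(\Qbar)$ identifies a factor of $A$ with
$K(y)[N]$, and we let $c_y$ be the character that $\theta$ induces on
$\gal(K(y)[N])$. The equivariance of $\theta$ shows that the $c_y$ are
$\psi$-characters satisfying (a). The definition of $\theta$ gives (c).

To prove (b), let $\fr$ be one of the primes chosen for $D$, and let $u$
be the prime of $K'$ below it. Then $\fr$ embeds $K_D[N]$ into
$K'_u=K_v$, so $f_D$ defines an element $\partial f_D\in R$. By the
choice of $\lambda$, this element has valuation $-n_y$ at each point $y$
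of the support of $D$, and is a unit at the other points of $Y$.
Therefore
\[
0=\theta(\partial f_D)=-\sum_yn_yc_y(\operatorname{Frob}_\fr).
\]
The homomorphism $\sum n_yc_y$ factors through $\Gamma_D$, and these
Frobenius elements exhaust $\Gamma_D$.
\end{proof}

\subsection{Compatible systems come from homomorphisms}
Let $V$ be a curve over a number field $K$, and let $J$ be its Jacobian.

\begin{definition}
A \textbf{compatible system} on $V$ is a family $c_y\in H(K(y))$, for
$y\in V(\Qbar)$, such that $c_{\sigma y}=\sigma c_y$ for
$\sigma\in\gal(K)$, and $\sum n_yc_y=0$ on $\gal(K_D[\infty])$ for every
principal divisor $D=\sum n_yy$.
\end{definition}

Put
\[
\cH=\varinjlim_LH^1(L,T\otimes\Q),\qquad
\mathbf E=E(\Qbar)\otimes_{\Z[i]}\Q_p,\qquad
\mathbf H=\Hom_{\Qbar}(J,E)\otimes_{\Z[i]}\Q_p.
\]
By (H3), every $H(L)$ embeds into $\cH$. By the Mordell--Weil theorem,
$\kappa$ extends to an injective linear map $\mathbf E\to\cH$. If
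$h_1,\ldots,h_r$ is a $\Z[i]$-basis of $\Hom_{\Qbar}(J,E)$, then
\begin{equation}\label{eq:onto}
(h_1,\ldots,h_r)\colon J\to E^r\quad\text{is surjective.}
\end{equation}

\begin{proposition}\label{prop:rigid}
For every compatible system on $V$ there is a $\gal(K)$-invariant
$f\in\mathbf H$ such that $c_y-c_{y'}=\kappa(f(y-y'))$ in $\cH$ for all
$y,y'\in V(\Qbar)$.
\end{proposition}

\begin{proof}
By linearity, the system defines a $\gal(K)$-equivariant homomorphism
$J(\Qbar)\to\cH$, $a\mapsto c_a$.

\step{A}{Bounded denominators}
For $c\in\cH$ and $x\in\gal(K[\infty])$ put $c(x)=c(x^n)/n$, with $n$
sufficiently divisible. This is linear in $c$, and it is the usual value
if $c\in H(L)$ and $x$ fixes $L$. If the orbit of $y$ under $x$ has
length $l$, then
\[
\sum_{j<l}c_{x^jy}(x)=l\,c_y(x)=c_y(x^l)\in T.
\]
Let $e$ be the degree of some closed point of $V$. If $x$ fixes
$b\in J(\Qbar)$, then $eb$ is represented by an $x$-invariant divisor,
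since $e$ kills the obstruction in the Brauer group. Hence
$c_b(x)\in e^{-1}T$.

\step{B}{One point at a time}
Let $a\in J(\Qbar)$. Choose $L\supseteq K$ with $a\in J(L)$ and
$c_a\in H(L)$. Let $\Delta\leq\gal(L)$ be the kernel of the action on
$T_p(J\times E)$, and let $\kappa_a\colon\Delta\to T_pJ$ be the Kummer
homomorphism of $a$. If $\kappa_a(x)=0$, then $x$ fixes points $b_n$
with $p^nb_n=a$. By Step~A, $c_a(x)=p^nc_{b_n}(x)\in p^ne^{-1}T$ for all
$n$, so $c_a(x)=0$.

It follows that $c_a|_\Delta=\varphi\circ\kappa_a$ for an equivariant
$\Z_p$-linear map $\varphi\colon\kappa_a(\Delta)\to T$. By Faltings
\cite{Fal}, $T_pJ\otimes\Q$ is a semisimple $\gal(L)$-module, and its
equivariant maps to $T_pE\otimes\Q$ come from $\Hom_L(J,E)\otimes\Q_p$.
So $\varphi$ is induced by some $f_a\in\mathbf H$, and
$c'=c_a-\kappa(f_a(a))$ vanishes on $\Delta$.

By Bogomolov \cite{Bog}, some $\sigma\in\gal(L)$ acts on
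$T_p(J\times E)$ as a scalar different from $1$. It is central modulo
$\Delta$. Hence $c'(x)=c'(\sigma x\sigma^{-1})=\psi(\sigma)c'(x)$ for
all $x\in\gal(L[\infty])$, and so $c'=0$. Thus $c_a=\kappa(f_a(a))$. As
$\kappa$ is injective, the map $a\mapsto f_a(a)\in\mathbf E$ is
additive.

\step{C}{Uniformity}
Call $b\in J(\Qbar)$ \emph{free over} a finite set
$\Sigma\subseteq J(\Qbar)$ if $h_1(b),\ldots,h_r(b)$ are linearly
independent in $\mathbf E$ modulo $\sum_{a\in\Sigma}\mathbf Ha$. Such
points exist by \eqref{eq:onto}, because $E(\Qbar)$ has infinite rank.
If $b$ is free over $\{a\}$, then the relation
\[
f_{a+b}(a)+f_{a+b}(b)=f_a(a)+f_b(b)
\]
forces $f_{a+b}=f_b$ and $f_a(a)=f_b(a)$.

Fix $a_0$ free over the empty set and put $f=f_{a_0}$. Given $a$, take
$b$ free over $\{a,a_0\}$. Then $f(a_0)=f_b(a_0)$, so $f=f_b$, and
$f_a(a)=f(a)$. Finally, $f$ is determined by $f(a_0)$. So it is unique,
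and therefore $\gal(K)$-invariant.
\end{proof}

\section{Obstructed curves}\label{sec:obstructed}

\subsection{Definition and examples}
Let $\Phi$ be a finite extension of $k_\fp=\Q_p$. A point $Q\in E(\Phi)$
has a Kummer homomorphism $\kappa(Q)\colon\gal(\Phi[\infty])\to T$. It
also has a logarithm $\log Q\in\Phi$, normalized by $d\log=\omega$,
which vanishes exactly when $Q$ is torsion. Both maps extend linearly to
$E(\Phi)\otimes_{\Z[i]}\Q_p$. On $E^d$ we apply them coordinatewise.

\begin{lemma}\label{lem:log}
If $Q\in E(\Phi)\otimes_{\Z[i]}\Q_p$ and $\kappa(Q)$ vanishes on an open
subgroup of $\gal(\Phi[\infty])$, then $\log Q=0$.
\end{lemma}

\begin{proof}
The logarithm identifies $(\varprojlim E(\Phi)/p^n)\otimes\Q$ with
$\Phi$, and $\Z[i]\otimes\Q_p$ acts on it through $k_\fp$. So the Kummer
map embeds this space into the summand $H^1(\Phi,T\otimes\Q)$ of
$H^1(\Phi,T_pE\otimes\Q)$. The character $\psi$ is nontrivial on
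$\gal(\Phi)$, so restriction to $\gal(\Phi[\infty])$ is injective by
Sah's lemma. Further restriction to an open subgroup is injective as
well.
\end{proof}

\begin{definition}
Let $C\subseteq E^d$ be a curve over a number field $K$.
\begin{enumerate}
\item $C$ is \textbf{isolated} if $C\cap(C+a)=\emptyset$ for every
nonzero torsion point $a\in E^d(\Qbar)$.
\item Let $L/K$ be finite. An element $c\in H(L)^d$ \textbf{lies locally
on $C$} if for every $\fP\mid\fp$ there is $Q\in C(L_\fP)$ such that
$c=\kappa(Q)$ on $\gal(L_\fP[\infty])$. We say that $C$ is
\textbf{obstructed over $L$} if no such $c$ exists.
\end{enumerate}
\end{definition}

If $C$ is obstructed over $L$, then $C(L)=\emptyset$. An isolated curve
is stable under no nonzero translation. In particular it is not a
translate of an elliptic curve, so its genus is at least $2$.

We use the following uniform form of the Manin--Mumford theorem. In a
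fixed abelian variety over a number field, with a fixed projective
embedding, the number and the degrees of the maximal torsion cosets of a
subvariety are bounded in terms of its degree
(Galateau--Mart\'{\i}nez \cite{GM}; see Hindry \cite{Hin} for
subvarieties over a fixed number field, the case needed here).

\begin{proposition}\label{prop:exist}
Over every number field $K\supseteq k$ there is an isolated curve
$C\subseteq E^5$ that is obstructed over $K$.
\end{proposition}

\begin{proof}
Embed $E^5$ into $\mathbb P^n$, and consider its intersections $C$ with
four hypersurfaces of degree $n+1$. By Bertini's theorem, $C$ is a curve
for a dense open set of quadruples of forms.

For these curves, the varieties $C-C$ have dimension at most $2$ and
bounded degree. So the number and the degrees of their maximal torsion
cosets $a+B$ are bounded. Only finitely many abelian subvarieties $B$
can occur. If $C$ is defined over $K$, then $\gal(K)$ permutes the
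cosets, so the image of $a$ in $E^5/B$ is a torsion point of bounded
degree. By Northcott's theorem there are finitely many such points.
Hence a single closed set $Z\subseteq E^5_{\Qbar}$, of dimension at most
$2$, contains the torsion points of $C-C$ for all our curves $C$ that
are defined over $K$.

The pairs of distinct points of $E^5$ with difference in $Z$ form a
variety of dimension at most $7$. Passing through a given pair imposes
$8$ independent linear conditions on the four forms. So, for a dense
open set of quadruples, $C$ contains no such pair. If such a quadruple
is defined over $K$, then $C$ is isolated.

Let $v\mid\fp$ be a prime of $K$. The norm form of an extension of $K_v$
of degree $n+1$ has no zero in $\mathbb P^n(K_v)$, and the same holds
for nearby forms. Choose the quadruple over $K$, in the above open sets,
with its first member close to this norm form. Then $C(K_v)=\emptyset$,
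so $C$ is obstructed over $K$.
\end{proof}

\subsection{Persistence of the obstruction}
The lack of local points cannot persist in a locally closed field. The
next theorem shows that the global obstruction can.

\begin{theorem}\label{thm:persist}
Let $K$ be admissible and let $C\subseteq E^d$ be an isolated curve that
is obstructed over $K$. Let $V$ be a curve over $K$ with no nonconstant
$K$-morphism to $C$, and let $K^\sharp/K$ be finite. Then there are
infinitely many closed points $P\in V$ such that $K(P)$ is linearly
disjoint from $K^\sharp$ and $C$ is obstructed over $K(P)$.
\end{theorem}

\begin{proof}
We may assume that $K[1]\subseteq K^\sharp$. Exhaust $V(\Qbar)$ by an
increasing sequence of finite Galois stable sets $Y_N$. Exhaust the
principal divisors by an increasing sequence of finite sets $\cD_N$,
supported on $Y_N$. Let $P_N$ be the point given by
Proposition~\ref{prop:finite} for $N$, $Y_N$ and $\cD_N$. The fields
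$L_N=K(P_N)$ are admissible, and their degrees tend to infinity. If the
theorem fails, then for every large $N$ some $c^{(N)}\in H(L_N)^d$ lies
locally on $C$.

\step{A}{Passing to the limit}
By (H1), Proposition~\ref{prop:finite} applies to the coordinates of
$c^{(N)}$ modulo $p^N$. We obtain $d$-tuples $c_y^{(N)}$, for
$y\in Y_N$, which we restrict to $\gal(K(y)[\infty])$. By (H2) and a
diagonal argument, we may pass to a subsequence along which $c_y^{(N)}$
modulo $p^j$ is eventually constant, for every $y$ and $j$. By parts (a)
and (b) of the proposition, the limits $c_y\in H(K(y))^d$ form a
$d$-tuple of compatible systems.

Fix $y$ and $\fP\mid\fp$. By part (c), there is
$Q^{(N)}\in C(K(y)_\fP)$ such that
$c_y^{(N)}\equiv\kappa(Q^{(N)})\pmod{p^N}$ on $\gal(K(y)_\fP[\infty])$.
The space $C(K(y)_\fP)$ is compact, and $\kappa$ is locally constant
modulo each $p^j$. So an accumulation point $Q_y\in C(K(y)_\fP)$
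satisfies
\begin{equation}\label{eq:Qy}
c_y=\kappa(Q_y)\quad\text{on }\gal(K(y)_\fP[\infty]).
\end{equation}
By Proposition~\ref{prop:rigid} there is
$f\in\Hom_K(J,E^d)\otimes_{\Z[i]}\Q_p$ with
$c_y-c_{y'}=\kappa(f(y-y'))$. We show that both $f=0$ and $f\neq0$ are
impossible.

\step{B}{The case $f=0$}
All $c_y$ then define the same element $c\in\cH^d$. It is
$\gal(K)$-invariant, so it lies in $H^1(K,T\otimes\Q)^d$. As a
homomorphism on $\gal(K[\infty])$ it is unramified outside $2p$, since
this holds on an open subgroup and the target is torsion free.

The open subgroup $c^{-1}(T^d)$ contains $\gal(K(y)[\infty])$ for all
$y$. So its fixed field is a finite extension of $K[\infty]$ contained
in every $K(y)[\infty]$. But $K[\infty]$ is Hilbertian, being abelian
over $K$ \cite[Theorem~16.11.3]{FJ}, and $V$ is geometrically integral.
Hence some $K(y)[\infty]$ is linearly disjoint from this extension,
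which must therefore be trivial. Thus $c\in H(K)^d$.

Let $\fP\mid\fp$, pick any $y$, and let $Q=Q_y$. For
$\sigma\in\gal(K_\fP)$ we have $\sigma c=c$. By \eqref{eq:Qy} and
Lemma~\ref{lem:log}, the point $\sigma Q-Q$ is torsion. As $C$ is
isolated, $\sigma Q=Q$. So $Q\in C(K_\fP)$. The homomorphisms $c$ and
$\kappa(Q)$ agree on an open subgroup of $\gal(K_\fP[\infty])$, hence on
the whole group. So $c$ lies locally on $C$, although $C$ is obstructed
over $K$.

\step{C}{The case $f\neq0$: an analytic map}
Fix $\fP\mid\fp$ and $y_0\in V(\Qbar)$, and put $\Phi=K(y_0)_\fP$. The
function
\[
\lambda\colon V(\Phi)\to\Phi^d,\qquad\lambda(y)=\log f(y-y_0),
\]
is locally analytic. Its differential is a tuple
$(\eta_1,\ldots,\eta_d)$ of regular differentials on $V_\Phi$, namely
the pullbacks of $\omega$ by the coordinates of $f$. By \eqref{eq:onto}
the map $h\mapsto h^*\omega$ is injective on $\mathbf H$, so some
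$\eta_j$ is nonzero. For algebraic $y\in V(\Phi)$ we have
$Q_y\in C(\Phi)$. By \eqref{eq:Qy} and Lemma~\ref{lem:log},
\[
\log Q_y=\log Q_{y_0}+\lambda(y).
\]

Choose distinct algebraic points $y_n\in V(\Phi)$ tending to $y_0$, such
that $Q_{y_n}$ tends to some $Q\in C(\Phi)$. Then
$\log Q=\log Q_{y_0}$. Let $\omega_j$ be the pullback of $\omega$ to $C$
by the $j$th projection. Some $\omega_j$ does not vanish at $Q$, and the
corresponding coordinate $\log_j$ is an analytic chart of $C$ at $Q$.
Define an analytic germ $q\colon(V,y_0)\to(C,Q)$ by
$\log_jq=\log_jQ+\lambda_j$. Then $q(y_n)=Q_{y_n}$ for large $n$. So the
analytic function $\log q-\log Q-\lambda$ vanishes at these points, and
hence identically. Differentiating gives
\[
q^*\omega_j=\eta_j\qquad\text{for all }j.
\]
In particular $q$ is not constant.

\step{D}{The case $f\neq0$: an algebraic map}
Since $C$ is not a translate of an elliptic curve, some ratio
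$\omega_j/\omega_l$ is a nonconstant function on $C$. Its pullback by
$q$ is the rational function $\eta_j/\eta_l$. So the graph of $q$ lies
on an algebraic curve in $V\times C$. Let $V'$ be the normalization of
its Zariski closure over $\bar\Phi$, with projections $\pi\colon V'\to V$
and $g'\colon V'\to C$. Then $g'^*\omega_j=\pi^*\eta_j$ for all $j$. By
the injectivity of $h\mapsto h^*\omega$ for the Jacobian $J'$ of $V'$,
\[
g'_*=f\circ\pi_*\quad\text{in }\Hom(J',E^d)\otimes_{\Z[i]}\Q_p.
\]
If $\pi(z)=\pi(z')$, it follows that $g'(z)-g'(z')$ is torsion, and
hence zero, as $C$ is isolated. So $g'$ factors through a nonconstant
morphism $g\colon V_{\bar\Phi}\to C_{\bar\Phi}$, and $g_*=f$.

Thus $f$ is an actual homomorphism $J\to E^d$, defined over $K$. A
conjugate of $g$ under $\operatorname{Aut}(\bar\Phi/K)$ induces the same
homomorphism. It therefore differs from $g$ by a translation that
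preserves $C$, and such a translation is trivial. Hence $g$ is defined
over $K$, contrary to the assumption on $V$.
\end{proof}

\begin{corollary}\label{cor:persist}
Let $K$, $C$ and $K^\sharp$ be as in Theorem~\ref{thm:persist}. Let $V$
be a geometrically integral $K$-variety with no rational map to $C$ over
$K$. Then $V$ has a closed point $P$ such that $K(P)$ is linearly
disjoint from $K^\sharp$ and $C$ is obstructed over $K(P)$.
\end{corollary}

\begin{proof}
We may assume that $n=\dim V\geq1$. After shrinking $V$, a general linear
projection makes it a fiberwise dense open subset of a smooth projective
family of curves $\bar V\to B$, with $B$ open in $\mathbb A^{n-1}_K$.
Consider the reduced scheme of nonconstant morphisms from the fibers to
$C$. It is of finite type over $B$, since the Riemann--Hurwitz formula
bounds the degrees, and its fibers are finite by de Franchis' theorem.
After shrinking $B$, it is finite \'etale over $B$. It has no section,
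by the assumption on $V$. By Hilbert's irreducibility theorem, its fiber
over some $b\in B(K)$ has no $K$-point. Apply Theorem~\ref{thm:persist}
to $\bar V_b$, all but finitely many of whose points lie in $V$.
\end{proof}

\section{Applications to PAC fields}

\subsection{Proof of Theorem~\ref{thm:special}}
Choose $p\equiv1\pmod4$ unramified in $K$, so that $K$ is admissible.
Let $C$ be the curve of Proposition~\ref{prop:exist}, and apply
Corollary~\ref{cor:persist} to the nonempty open subsets of $V$. \qed

\subsection{Proof of Theorem~\ref{thm:main}}
Adjoin $i$ to the given number field and call the result $K_0$. Choose
$p$ and $C$ for $K_0$ as above. We construct number fields
$K_0\subseteq K_1\subseteq\cdots$ and finite extensions
$K_n^\sharp/K_n$, starting with $K_0^\sharp=K_0[1]$, such that
\begin{itemize}
\item $C$ is obstructed over $K_n$,
\item $K_{n+1}$ is linearly disjoint from $K_n^\sharp$ over $K_n$, and
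$K_{n+1}K_n^\sharp\subseteq K_{n+1}^\sharp$.
\end{itemize}
In particular all the $K_n$ are admissible.

At step $n$ we carry out a task of one of two kinds. A task of the first
kind is a geometrically integral variety $V$ over $K_n$. If $V$ has no
rational map to $C$ over $K_n$, we put $K_{n+1}=K_n(P)$, with $P$ as in
Corollary~\ref{cor:persist}. Otherwise we put $K_{n+1}=K_n$. A task of
the second kind is a polynomial $h(x,y)$ over $K_n$, of positive degree
in $y$. Here $K_{n+1}=K_n$. If $h$ is irreducible, we choose an
$a\in K_n$, not used before, such that $h(a,y)$ is irreducible of the
same degree, and we put a root of $h(a,y)$ into $K_{n+1}^\sharp$. There
are countably many tasks over each $K_n$. So we can arrange that each of
them, after extension of scalars, is carried out at infinitely many
later steps.

Let $M=\bigcup_nK_n$. Then $C(M)=\emptyset$, and $M$ is linearly
disjoint from $K_n^\sharp$ over $K_n$ for every $n$.

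For (a), let $V$ be a geometrically integral $M$-variety with no
rational map to $C$. It is defined over some $K_n$, so it acquires a
point at a later step. Conversely, if $V$ is smooth, has an $M$-point,
and has a rational map to $C$, then $C(M)\neq\emptyset$ by the
Lang--Nishimura lemma. This is impossible.

For (b) it suffices to treat a proper finite extension $M'$, since
algebraic extensions of PAC fields are PAC \cite[Corollary~11.2.5]{FJ}.
Let $V$ be a smooth affine geometrically integral $M'$-variety, and let
$W$ be its Weil restriction to $M$. Over $\Qbar$, the variety $W$ is a
product of $[M':M]\geq2$ factors, which $\gal(M)$ permutes transitively.
Dominant maps to a curve of genus at least $2$ do not move in families.
So a dominant rational map from a product to $C$ factors through exactly
one of the factors. Hence $W$ has no dominant rational map to $C$ over
$M$. It has no constant one either, as $C(M)=\emptyset$. By (a),
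$V(M')=W(M)\neq\emptyset$.

For (c), note first that $i\in M$. By the Frey--Prestel theorem
\cite[Corollary~11.5.5]{FJ}, a PAC subfield of $\Qbar$ with a nontrivial
Henselian valuation equals $\Qbar$. So by (b), every Henselization of
$M$ is either $\Qbar$ or $M$. In the latter case, any proper finite
extension of $M$ would be Henselian and PAC, hence equal to $\Qbar$. As
$M\neq\Qbar$ and $i\in M$, this contradicts the Artin--Schreier theorem.

For (d), the tasks of the second kind make $M$ Hilbertian. If a smooth
connected $M$-variety of dimension one has an $M$-point, then by (a) so
does each of its nonempty open subsets. Thus $M$ is ample. The group
$\gal(M)$ is torsion free, and by (b) it has a projective open subgroup.
A torsion free profinite group has the same cohomological dimension as
its open subgroups \cite{Ser}, so $\gal(M)$ is projective. By Pop
\cite{Pop}, every finite split embedding problem over a Hilbertian ample
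field is solvable. Together with projectivity, this makes every finite
embedding problem over $M$ solvable. By Iwasawa's theorem
\cite[Theorem~24.8.1]{FJ}, $\gal(M)$ is free of countably infinite rank.
\qed

\subsection{Proof of Theorem~\ref{thm:solv}}\label{sec:solv}
This argument does not depend on the preceding sections. It uses
auxiliary totally ramified primes, as do \cite{MR} and \cite{Sik}.

Let $E_1$ be an elliptic curve over $\Q$ whose Galois representation
modulo $5$ is surjective. Since $H^1(k,E_1[5])$ is infinite and
$E_1(k)/5$ is finite, there is a torsor $C_1$ under $E_1$ over $k$ of
order $5$.

Let $K$ be a number field with $k\subseteq K\subseteq\Q^{\rm solv}$ and
$C_1(K)=\emptyset$. Let $\ell$ be a prime number, and prescribe cyclic
extensions of degree $1$ or $\ell$ of finitely many completions of $K$.
We claim that they are realized by a cyclic extension $L/K$ of degree
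$\ell$ with $C_1(L)=\emptyset$. For $\ell\neq5$ any extension given by
the Grunwald--Wang theorem will do.

Let $\ell=5$. The class of $C_1$ has finitely many lifts
$\xi\in H^1(K,E_1[5])$, all of them nonzero. The group
$\gal(K(E_1[5])/K)$ contains the perfect group
$\mathrm{SL}_2(\mathbb F_5)$, hence the scalar $-1$. By Sah's lemma each
$\xi$ stays nonzero over $K(E_1[5])$. By Chebotarev's theorem there is a
prime $v_\xi\nmid5$, split completely in $K(E_1[5])$, at which $\xi$ is
locally nonzero. We take it outside the prescribed primes and of good
reduction for $E_1$ and $C_1$. As $\mu_5\subseteq K_{v_\xi}$, the
Grunwald--Wang theorem gives an $L$ with the prescribed completions that
is ramified at every $v_\xi$.

Suppose that $Q\in C_1(L)$, and let $D$ be the sum of the five
conjugates of $Q$, as a divisor. The scheme $\{x\in C_1\mid 5x\sim D\}$
is a torsor under $E_1[5]$, whose class is one of the lifts $\xi$. At
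$v_\xi$ all conjugates of $Q$ have the same reduction. That reduction is
a point of the torsor over the residue field of $v_\xi$. By Hensel's
lemma $\xi$ vanishes at $v_\xi$. This contradiction proves the claim.

Every finite Galois extension of a field $\Q_q$ is a tower of cyclic
extensions of prime degree. So finitely many applications of the claim
produce a number field all of whose completions over $q$ contain a given
such extension. Starting from $k$, treat these countably many local
extensions in turn. The union of the resulting number fields is a
locally closed subfield of $\Q^{\rm solv}$ over which $C_1$ has no
point. \qed

\subsection{A problem}
Our obstruction excludes all points of a curve. It does not show that a
curve with a rational point gains no further points, and indeed the
field of Theorem~\ref{thm:main} is ample. The following therefore
remains open.

\begin{problem}
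Is there a non-ample subfield of $\Qbar$ all of whose proper algebraic
extensions are PAC?
\end{problem}

\end{document}
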